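\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\KP}{\gamma^{\rm KP}}
\newcommand{\LW}{\gamma^{\rm LW}}

\title[Stability of the topological entanglement entropy]{Stability of the Topological Entanglement Entropy and of Haag Duality under Perturbations of Frustration-Free Spin Models}
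\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study weak short-range perturbations of two-dimensional frustration-free models whose ground state satisfies the entanglement bootstrap axioms. Examples are the toric code, the quantum double models and the Levin--Wen models. We prove that the Kitaev--Preskill and Levin--Wen combinations of von Neumann entropies in the perturbed ground state converge, for large regions, exactly to their unperturbed value. No symmetry or solvability of the perturbation is assumed, and its allowed strength does not depend on the size of the regions. We also prove that the perturbed state satisfies Haag duality for every cone, in the exact rather than the approximate sense. The proofs combine the spectral flow with a dichotomy that holds for every pure state: the conditional mutual information carried to infinity along the boundary of a region is either zero or at least $1/4$.
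\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Stability of the topological entanglement entropy}

In the exactly solvable models of two-dimensional topological order, the ground state entropy of a disc $R$ has the form
\[
S(R)=a|\partial R|-\log\mathcal D,
\]
where $\mathcal D$ is the total quantum dimension of the anyons \cite{HIZ,KP,LW}. Kitaev and Preskill \cite{KP} and Levin and Wen \cite{LW} gave linear combinations of entropies in which the boundary terms cancel. They argued that what remains, the \emph{topological entanglement entropy}, does not change when the Hamiltonian is deformed without closing the gap. The question treated here is whether this is true for
\[
H(s)=H+sV,
\]
where $H$ is one of the solvable models, $V$ is an arbitrary short-range perturbation, and $s$ is small but fixed as the regions grow.

Stability of the gap of $H(s)$ was proved by Bravyi, Hastings and Michalakis \cite{BHM}. Their strategy was extended by Michalakis and Zwolak \cite{MZ} and by Nachtergaele, Sims and Young \cite{NSY2,NSY3}. It shows that the perturbed and unperturbed ground states are related by a quasi-local automorphism. This alone does not answer the question. An example of Bravyi, reported in \cite{ZH}, shows that a circuit of finite depth can add a \emph{spurious} constant to the entropy, even starting from a product state; see also \cite{WDC,KB}. In these examples, information is carried over arbitrarily long distances along the boundary of the region.

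The strongest general results known to us are one-sided. Kim, Levin, Lin, Ranard and Shi \cite{KLLRS} proved that a finite-depth circuit applied to a solvable model cannot lower the topological entanglement entropy below $\log\mathcal D$, and Levin \cite{Levin} gave a more general derivation of this inequality. Equality has been studied in first-order perturbation theory \cite{Kim}, and for R\'enyi entropies of the toric code in a field \cite{HH}. The area law is stable along gapped paths \cite{VMV}, and a recent preprint derives it in two dimensions from the gap alone \cite{OAI}, but these bounds concern only the leading term. Decay of conditional mutual information persists throughout a phase when the conditioning region shields the other two regions from each other \cite{Yi}. That geometry excludes the one responsible for spurious terms. To our knowledge, equality has not been proved on any open set of Hamiltonians with topological order.

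A parallel question arises in the operator algebraic theory of anyons. \emph{Haag duality} for a cone states that every operator commuting with the observables outside the cone belongs to the von Neumann algebra of the cone. It is known for the toric code \cite{Naa}, for abelian quantum doubles \cite{FN}, and for a large class of non-abelian solvable models \cite{OPR}. It is equivalent to uniqueness of purifications \cite{LSW}. For perturbed models one uses Ogata's approximate Haag duality \cite{Ogata}, which is preserved by quasi-local automorphisms. We will see that the exact property also survives small perturbations, and that this is the reason for the stability of the entropy.

\subsection{The strategy and main results}

One feature of the gap stability proof in \cite{NSY2} guides our approach: the spectral flow \cite{HW,BMNS} is generated by a sum of anchored local terms, so it can be compared with the identity one term at a time, with errors proportional to $s$. The two proofs are also alike in that the remaining error is never shown directly to vanish. It is bounded \emph{relative} to the object under study, with a constant less than one, and then absorbed. In \cite{NSY2} that object is the Hamiltonian. Here it is an operator in the commutant of a cone algebra.

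The central quantity is
\begin{equation}\label{Delta}
\Delta(C;B,D)=S(C|B)+S(C|D),
\end{equation}
where $C$ is a disc and $B,D$ are two arcs that together form an annulus around it. It vanishes in the solvable models \cite{SKK}. We proceed in three steps.

In the first step we delete all terms of the generator that meet a closed curve inside the annulus. This makes $\Delta$ vanish. The deletion affects the entropies appreciably only near the two points where the curve passes from $B$ to $D$. Hence $\Delta=O(|s|)$ in the perturbed state, at every length scale.

In the second step we turn this bound into an exact statement. A recovery map shows that every $Y$ in the commutant of the outside of a cone is within distance $O(|s|^{1/2})\|Y\|$ of the algebra of the cone. Iterating gives Haag duality. It follows that $\Delta$ tends to zero when $C$ is fixed and the annulus grows.

In the third step a more careful deletion shows that $\Delta$ also tends to zero when $C$, $B$ and $D$ grow together. The regions defining the topological entanglement entropy can then be moved, at vanishing cost, to a place where the perturbation has been switched off. The results are Theorem~\ref{thm:main} and Corollary~\ref{cor:ham}.

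\subsection{Summaries of the sections}

\begin{description}
\item[Section \ref{sec:setup}] We fix notation, state the assumption on the unperturbed state, recall what is needed about the spectral flow, and formulate the main theorem.
\item[Section \ref{sec:delete}] We estimate the change of an entropy when terms of the generator are deleted (Proposition~\ref{prop:delete}) and derive the scale-independent bound on $\Delta$.
\item[Section \ref{sec:haag}] We prove a criterion for Haag duality that applies to any pure state and any region (Theorem~\ref{thm:dichotomy}).
\item[Section \ref{sec:tee}] We show that the bootstrap axioms are restored at large scales and identify the limit of the topological entanglement entropy.
\end{description}

\section{General framework and statement of the results}\label{sec:setup}

\subsection{Quantum spin systems and entropies}

Each site of $\bZ^2$ carries the Hilbert space $\mathbb C^q$. We write $\cA_X$ for the $C^*$-algebra of observables in $X\subset\bZ^2$, and $\cA=\cA_{\bZ^2}$. Distances are taken in the maximum norm, and $b_x(m)$ is the square of radius $m$ centered at $x$. The boundary $\partial R$ is the set of $x$ for which $b_x(1)$ meets both $R$ and $R^c$. The notation $a\lesssim b$ means $a\le Mb$ with $M$ depending only on $q$.

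For a state $\omega$ and finite $R$, let $S_\omega(R)$ be the von Neumann entropy of $\omega$ on $\cA_R$, with natural logarithms. We omit $\omega$ when it is clear, and write unions of disjoint sets by juxtaposition. As usual,
\[
S(C|B)=S(CB)-S(B),\qquad I(A:C|B)=S(C|B)-S(C|AB).
\]
For disjoint finite sets, $\Delta(C;B,D)$ is defined by \eqref{Delta}. The following consequences of strong subadditivity \cite{LR} are standard; compare \cite{SKK}.

\begin{lemma}\label{lem:ssa}
Let $C,B,D$ be disjoint finite sets.
\begin{enumerate}
\item[(i)] If the system $A$ purifies the state on $BCD$, then $\Delta(C;B,D)=I(A:C|B)\ge0$.
\item[(ii)] If $C\subset C'\subset BCD$, $B'\subset B\setminus C'$ and $D'\subset D\setminus C'$, then $\Delta(C;B,D)\le\Delta(C';B',D')$.
\item[(iii)] If $R\supset B$ is finite and disjoint from $CD$, then $0\le S(C|B)-S(C|R)\le\Delta(C;B,D)$.
\end{enumerate}
\end{lemma}

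\begin{proof}
Purity gives $S(C|D)=-S(C|AB)$, hence (i). By the chain rule, transferring sites from $B$ to $C$ does not decrease $I(A:C|B)$, and by symmetry the same holds for $D$. Discarding sites of $B$ or $D$ does not decrease the conditional entropies in \eqref{Delta}. This proves (ii). For (iii), use $S(C|B)\ge S(C|R)\ge -S(C|D)$.
\end{proof}

A \emph{cone} is the set of lattice points in a planar sector with opening angle in $(0,2\pi)$. Let $(\cH,\pi,\Omega)$ be the GNS triple of $\omega$. We say that $\omega$ satisfies \emph{Haag duality} for $\Lambda\subset\bZ^2$ if
\begin{equation}\label{haag}
\pi(\cA_{\Lambda^c})'=\pi(\cA_\Lambda)''.
\end{equation}

\subsection{The unperturbed state}

The \emph{frame} of a rectangle $C$ is the cycle $W$ of sites at distance $1$ from $C$. A set $B$ of consecutive sites of $W$ is an \emph{admissible arc} if $B=W$, or if $B$ and $W\setminus B$ both have at least three sites.

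\begin{assumption}[Bootstrap axioms]\label{ass}
The state $\sigma$ is translation invariant, and
\[
\Delta_\sigma(C;B,W\setminus B)=0
\]
for every rectangle $C$ with frame $W$ and every admissible arc $B$.
\end{assumption}

The cases $B=W$ and $B\ne W$ are the axioms A0 and A1 of Shi, Kato and Kim \cite{SKK}. They hold for product states. After spins are grouped into large enough cells, they hold for the toric code, the quantum double models and the Levin--Wen models. In these models the entropy of a region is a sum of local boundary terms, minus $\log\mathcal D$ for each boundary curve \cite{HIZ,LW,SKK}.

To define the topological entanglement entropy at scale $L$, tile $\bZ^2$ by the \emph{bricks}
\[
\big([0,2L)\times[0,L)\big)\cap\bZ^2+\big((2i+j)L,\,jL\big),\qquad i,j\in\bZ .
\]
Every brick has six neighbors and shares a segment of length $L$ with each. For a \emph{triple} $T=(A,B,C)$ of mutually neighboring bricks, set
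\begin{equation}\label{KP}
\begin{split}
\KP_\omega(T)&=S(AB)+S(BC)+S(CA)-S(A)-S(B)-S(C)-S(ABC)\\
&=I(A:B|C)-I(A:B).
\end{split}
\end{equation}
For the annulus $N$ formed by the neighbors $1,\dots,6$ of a brick, labeled cyclically, set
\[
\LW_\omega(N)=\tfrac12\, I(1:4|2356).
\]
In the solvable models both quantities equal $\log\mathcal D$.

\subsection{Anchored generators and the spectral flow}

\begin{defn}
A \emph{generator} $K$ is a finite family of continuous self-adjoint functions $[0,1]\ni t\mapsto K(x,m,t)\in\cA_{b_x(m)}$, labeled by $x\in\bZ^2$ and $m\ge0$. Its norm is
\[
\|K\|=\sup_{x,m,t}\,(1+m)^{12}\|K(x,m,t)\| .
\]
Let $U_K$ be the propagator of $\sum_{x,m}K(x,m,t)$ from time $0$ to time $1$, and put $\omega_K=\sigma(U_K^*\,\cdot\,U_K)$. We denote by $\cS_\kappa$ the weak$^*$ closure of $\{\omega_K:\|K\|\le\kappa\}$.
\end{defn}

The set $\cS_\kappa$ is weak$^*$ compact and is mapped to itself by translations. It contains the perturbed ground states, by the following known result.

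\begin{thm}[{\cite[Sections 2 and 3]{NSY3}, \cite[Section 4.3]{NSY2}}]\label{thm:NSY}
Let $H$ be a translation invariant, finite-range, frustration-free Hamiltonian whose terms are commuting projections. Assume that it satisfies Local Topological Quantum Order (LTQO), and let $\sigma$ be its zero-energy state. Given $a>0$ and $\theta\in(0,1]$, there are $s_1>0$ and $M_1<\infty$ with the following property. Let
\begin{equation}\label{V}
V=\sum_{x,m}\Phi(x,m),\qquad \Phi(x,m)^*=\Phi(x,m)\in\cA_{b_x(m)},\qquad \|\Phi(x,m)\|\le e^{-am^\theta}.
\end{equation}
For $|s|<s_1$, the model $H+sV$ has a gapped ground state $\omega_s=\lim_n\sigma\circ\alpha_s^{(n)}$. Here $\alpha^{(n)}_s$ is the spectral flow for the perturbation restricted to $b_0(n)$. It is generated by $\sum_{x\in b_0(n)}\sum_m\Psi_n(x,m,s)$, with continuous self-adjoint terms $\Psi_n(x,m,s)\in\cA_{b_x(m)}$ of norm at most $M_1(1+m)^{-12}$.
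\end{thm}

The cited bounds on $\Psi_n$ decay faster than any power; we have recorded only what we use. Rescaling the parameter interval to $[0,1]$ and truncating the sum over $m$ shows that
\begin{equation}\label{inS}
\omega_s\in\cS_{M_1|s|}.
\end{equation}
LTQO for the models named above is proved in \cite{BHM,Cui,QW}. The state $\omega_s$ is also the thermodynamic limit of the ground states on tori \cite[Section 7]{NSY2}.

\subsection{Main results}

Let $\eta_\omega(L)$ be the supremum of $\Delta_\omega(C;B,D)$, where $C$ is a brick of scale $L$, $B$ is a union of cyclically consecutive neighbors of $C$, and $D$ is the union of the remaining neighbors. We allow $B$ or $D$ to be empty.

\begin{thm}\label{thm:main}
There is $\kappa_0>0$, depending only on $q$, such that the following hold whenever $\sigma$ satisfies Assumption~\ref{ass}.
\begin{enumerate}
\item[(i)] Every $\omega\in\cS_{\kappa_0}$ is pure and satisfies Haag duality for every cone.
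\item[(ii)] $\eta_\omega(L)\to0$ as $L\to\infty$, uniformly in $\omega\in\cS_{\kappa_0}$.
\item[(iii)] As $L\to\infty$,
\[
\KP_\omega(T)-\KP_\sigma(T)\to0\qquad\text{and}\qquad \LW_\omega(N)-\LW_\sigma(N)\to0,
\]
uniformly in $\omega\in\cS_{\kappa_0}$ and in the positions of $T$ and $N$.
\end{enumerate}
\end{thm}

Together with \eqref{inS}, this answers the question posed in the introduction.

\begin{cor}\label{cor:ham}
Let $H$ be the toric code, a quantum double model or a Levin--Wen model, with total quantum dimension $\mathcal D$. Given $a$ and $\theta$, there is $s_0>0$ such that for all $V$ as in \eqref{V} and all $|s|<s_0$, the ground state $\omega_s$ satisfies Haag duality for every cone, and
\[
\lim_{L\to\infty}\KP_{\omega_s}(T)=\lim_{L\to\infty}\LW_{\omega_s}(N)=\log\mathcal D .
\]
\end{cor}

\begin{remk}
The examples in \cite{ZH,WDC} show that (iii) fails without a bound on the size of the generator. We make no claim about how common such exceptions are far from the solvable point. The proof of (ii) uses compactness and gives no rate of convergence.
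\end{remk}

\section{Deleting terms of the generator}\label{sec:delete}

\subsection{Continuity of the entropy}

For $W\subset\bZ^2$, let $K^W$ be obtained from $K$ by deleting all terms $K(x,m,\cdot)$ with $b_x(m)\cap W\neq\emptyset$. Clearly $\|K^W\|\le\|K\|$. We need a bound on the effect of this operation that does not involve the size of the region.

We use the small incremental entangling theorem of Van Acoleyen, Mari\"en and Verstraete \cite{VMV}. It implies that for a self-adjoint $h\in\cA_X$, any state $\omega$ and any finite $R$, the state $\omega'=\omega(e^{ih}\cdot e^{-ih})$ satisfies
\begin{equation}\label{SIE}
|S_{\omega'}(R)-S_\omega(R)|\lesssim|X|\,\|h\| .
\end{equation}
The left side is zero unless $X$ meets both $R$ and $R^c$. The next argument adapts the proof of stability of the area law in \cite{VMV}.

\begin{prop}\label{prop:delete}
If $\|K\|\le\kappa\le1$, then for every $W\subset\bZ^2$ and every finite $R$,
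\[
|S_{\omega_K}(R)-S_{\omega_{K^W}}(R)|\lesssim\kappa\sum_{w\in W}\big(1+\dist(w,\partial R)\big)^{-3}.
\]
\end{prop}

\begin{proof}
For $\lambda\in[0,1]$, let $U_\lambda(t',t)$ be the propagator of $K^W+\lambda(K-K^W)$. By Duhamel's formula, $\partial_\lambda U_\lambda(1,0)=-iG_\lambda U_\lambda(1,0)$, where
\[
G_\lambda=\sum_{(x,m)\ \rm deleted}Y_{x,m},\qquad Y_{x,m}=\int_0^1U_\lambda(1,t)K(x,m,t)U_\lambda(1,t)^*\,dt .
\]
The interpolating generator has norm at most $1$. The norms of its terms that contain two given sites $y,z$ therefore sum to $\lesssim(1+|y-z|)^{-9}$. Apply the Lieb--Robinson bound with the $F$-function $(1+r)^{-9}$ \cite[Sections 2.2.3 and 4.3]{NSY2}. If $\Pi_k$ is the normalized partial trace onto $b_x(k)$, it gives
\[
\|Y_{x,m}-\Pi_kY_{x,m}\|\lesssim\kappa(1+m)^{-10}(1+k-m)^{-7},\qquad k\ge m .
\]
Telescoping, we write $Y_{x,m}$ as a finite sum $\sum_{k\ge m}Y_{x,m,k}$ of self-adjoint terms $Y_{x,m,k}\in\cA_{b_x(k)}$ whose norms obey the same bound.

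Approximate the flow in $\lambda$ by Trotter products of these terms and apply \eqref{SIE} to each factor. The total change of $S(R)$ is
\begin{equation}\label{sum}
\lesssim\kappa\sum_{(x,m)\ \rm deleted}\ {\sum_{k\ge m}}^{\!*}\,(1+k)^2(1+m)^{-10}(1+k-m)^{-7},
\end{equation}
where the star restricts the sum to those $k$ for which $b_x(k)$ meets both $R$ and $R^c$. For such $k$ and for $w\in W\cap b_x(m)$ we have $\dist(w,\partial R)\le2k$. Hence
\[
(1+k)^2\lesssim(1+m)^5(1+k-m)^5\big(1+\dist(w,\partial R)\big)^{-3}.
\]
Insert this in \eqref{sum}. The sum over $k$ converges. For given $w$ and $m$ there are $(2m+1)^2$ choices of $x$, so the sum over $m$ converges as well.
\end{proof}

Deleting along a frame restores Assumption~\ref{ass} on that frame.

\begin{lemma}\label{lem:cut}
Let $W$ be the frame of a rectangle $C$ and let $B\subset W$ be an admissible arc. Then $\Delta(C;B,W\setminus B)=0$ in the state $\omega_{K^W}$, for every generator $K$.
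\end{lemma}

\begin{proof}
A square that avoids $W$ lies inside $C$ or outside $CW$. So $U_{K^W}$ is the product of a unitary in $\cA_C$ and a unitary in $\cA_{(CW)^c}$. Neither changes any of the four entropies in $\Delta(C;B,W\setminus B)$.
\end{proof}

\subsection{A bound at all length scales}

\begin{prop}\label{prop:apriori}
Let $\kappa\le1$ and $\omega\in\cS_\kappa$. Let $\Lambda$ be a cone and $o$ a site nearest to its apex. Put $C_n=b_o(n)$ and $N_n=b_o(3n)\setminus b_o(n)$. For all sufficiently large $n$,
\begin{equation}\label{apriori}
\Delta_\omega(C_n;N_n\cap\Lambda,N_n\setminus\Lambda)\lesssim\kappa,\qquad \Delta_\omega(C_n;N_n,\emptyset)\lesssim n^{-2}.
\end{equation}
Moreover, $\omega$ is pure.
\end{prop}

\begin{proof}
By continuity it suffices to prove \eqref{apriori} for $\omega=\omega_K$. Let $W$ be the frame of $b_o(2n)$. For $n$ large, depending only on $\Lambda$, the set $W\cap\Lambda$ is an admissible arc. By Lemma~\ref{lem:ssa}(ii) with $C'=b_o(2n)$, and Lemma~\ref{lem:cut}, both left sides in \eqref{apriori} vanish in the state $\omega_{K^W}$.

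It remains to apply Proposition~\ref{prop:delete}. The boundaries of all regions involved lie in $\partial b_o(n)\cup\partial b_o(3n)\cup\partial\Lambda$, and $\partial\Lambda$ does not occur in the second estimate. The first two sets are at distance at least $n-2$ from $W$. Since $|W|\lesssim n$, they contribute $\lesssim\kappa n^{-2}$.

The set $\partial\Lambda$ lies within distance $1$ of two rays starting at the apex. A site of $W$ within distance $t$ of such a ray is within distance $2t+1$ of the point on the ray at distance $2n+1$ from the apex. So $W$ has $\lesssim1+t$ sites within distance $t$ of $\partial\Lambda$, and $\partial\Lambda$ contributes $\lesssim\kappa$. This proves \eqref{apriori}.

For purity, suppose $\omega=\frac12(\omega_1+\omega_2)$, and adjoin a classical bit $F$ that records the index. Strong subadditivity gives $S(C_n|F)+S(C_n|N_n)\ge0$. Therefore
\[
I(F:C_n)\le\Delta_\omega(C_n;N_n,\emptyset)\to0 .
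\]
The left side is non-decreasing in $n$, so it vanishes for all $n$. Hence $\omega_1=\omega_2$.
\end{proof}

\section{Haag duality and conditional mutual information}\label{sec:haag}

\subsection{A criterion for Haag duality}

In this subsection $\omega$ is any pure state and $\Lambda$ is any subset of $\bZ^2$. For finite $E\subset\bZ^2$, define
\begin{equation}\label{fn}
f_n(\omega;E,\Lambda)=\Delta_\omega\big(E;\ (b_0(n)\cap\Lambda)\setminus E,\ (b_0(n)\setminus\Lambda)\setminus E\big).
\end{equation}
By Lemma~\ref{lem:ssa}, this is non-negative and non-increasing in $n$.

\begin{thm}\label{thm:dichotomy}
The following are equivalent.
\begin{enumerate}
\item[(a)] There are disjoint finite sets $C_n,N_n$ such that every finite set lies in $C_n$ for all large $n$, and
\[
\limsup_n\Delta_\omega(C_n;N_n\cap\Lambda,N_n\setminus\Lambda)<\tfrac14 .
\]
\item[(b)] $\omega$ satisfies Haag duality for $\Lambda$.
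\item[(c)] $\lim_nf_n(\omega;E,\Lambda)=0$ for every finite $E$.
\end{enumerate}
In particular, $\sup_E\lim_nf_n(\omega;E,\Lambda)$ is either $0$ or at least $\frac14$.
\end{thm}

The main point is the implication (a)$\Rightarrow$(b). Its last step is Riesz's lemma, as used in the perturbation theory of operator algebras. The implication (b)$\Rightarrow$(c) is a martingale convergence theorem for relative entropy, close in spirit to \cite{LSW}; we include a short proof.

Two results on finite-dimensional systems are needed. By the theorem of Fawzi and Renner \cite{FR}, for every state $\rho_{ABC}$ there is a channel $\cR$ from $B$ to $AB$ such that
\begin{equation}\label{FR}
\|\rho_{ABC}-(\cR\otimes{\rm id}_C)(\rho_{BC})\|_1\le2\sqrt{I(A:C|B)} .
\end{equation}
By Frenkel's formula \cite{Frenkel}, in the form given in \cite{HT}, the relative entropy of two states on a matrix algebra $\cM$ is
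\begin{equation}\label{Frenkel}
S_\cM(\omega\|\varphi)=\int_1^\infty\Big(\frac1\lambda\,p_\cM(\omega-\lambda\varphi)+\frac1{\lambda^2}\,p_\cM(\varphi-\lambda\omega)\Big)\,d\lambda,
\end{equation}
where $p_\cM(\ell)=\sup\{\ell(Y):Y\in\cM,\ 0\le Y\le1\}$.

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
We identify $\cA$ with its image under the irreducible representation $\pi$. For finite $Q$ there is a factorization $\cH=\cH_Q\otimes\cH^Q$, with $\cA_Q$ acting on the first factor. The vector $\Omega$ has finite Schmidt rank with respect to it.

\smallskip
\emph{(a)$\Rightarrow$(b).} Choose $\beta<1$ such that $2\Delta_\omega(C_n;N_n\cap\Lambda,N_n\setminus\Lambda)^{1/2}\le\beta$ for all large $n$. We claim the relative bound
\begin{equation}\label{relative}
\dist(Y,\cA_\Lambda'')\le\beta\|Y\|\qquad\text{for all }Y\in\cA_{\Lambda^c}' .
\end{equation}

Fix such a $Y$ and a large $n$. Write $C=C_n$, $B=N_n\cap\Lambda$, $D=N_n\setminus\Lambda$ and $Q=BCD$. Choose a finite-dimensional subspace $\cH_A\subset\cH^Q$ with $\Omega\in\cH_Q\otimes\cH_A$. Then $A$ purifies $BCD$. By Lemma~\ref{lem:ssa}(i), there is a channel $\cR$ for which the left side of \eqref{FR} is at most $\beta$.

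Since $Y$ commutes with $\cA_D$, its compression $\hat Y$ to $\cH_Q\otimes\cH_A$ is an operator on $ABC$. Define
\[
Y_n=(\cR^*\otimes{\rm id}_C)(\hat Y)\in\cA_{BC}.
\]
The map $\cR^*$ is unital and completely positive, so $\|Y_n\|\le\|Y\|$. The operator $\hat Y$ commutes with $\cA_{C\setminus\Lambda}$ and $\cR^*$ does not act on $C$. Hence $Y_n$ commutes with $\cA_{C\setminus\Lambda}$, which means that $Y_n\in\cA_\Lambda$. For unitaries $u,v\in\cA_C$,
\[
|\langle u\Omega,(Y-Y_n)v\Omega\rangle|=\Big|\Tr\big[\big(\rho_{ABC}-(\cR\otimes{\rm id}_C)(\rho_{BC})\big)\,u^*\hat Yv\big]\Big|\le\beta\|Y\| .
\]

Let $Y_\infty\in\cA_\Lambda''$ be a cluster point of $(Y_n)$ in the weak operator topology. Then $|\langle u\Omega,(Y-Y_\infty)v\Omega\rangle|\le\beta\|Y\|$ for all local unitaries $u,v$. By Kadison's transitivity theorem, every unit vector of $\cH$ equals $u\Omega$ for a unitary $u\in\cA$. Such a unitary is a norm limit of local unitaries. Thus $\|Y-Y_\infty\|\le\beta\|Y\|$, which is \eqref{relative}.

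Since $\cA_\Lambda''\subset\cA_{\Lambda^c}'$, the same argument applies to $Y-Y_\infty$. After $k$ repetitions we obtain $\dist(Y,\cA_\Lambda'')\le\beta^k\|Y\|$. Hence $Y\in\cA_\Lambda''$.

\smallskip
\emph{(b)$\Rightarrow$(c).} Let $B_n$ and $D_n$ be the second and third sets in \eqref{fn}, and put $\cM_n=\cA_{EB_n}$ and $\cN_n=\cA_{D_n}'$. The algebras $\cM_n$ increase and generate $\cM=\cA_{\Lambda\cup E}''$. The algebras $\cN_n$ decrease to $\cA_{\Lambda^c\setminus E}'$. Splitting off the matrix factor $\cA_{E\setminus\Lambda}$ shows that the latter algebra is generated by $\cA_{E\setminus\Lambda}$ and $\cA_{\Lambda^c}'$. By (b) it equals $\cM$.

Regard $\omega$ as the vector state of $\Omega$ on all bounded operators. Let $\varphi(Y)=\int\omega(u^*Yu)\,du$, with the Haar measure on the unitary group of $\cA_E$. Thus $\varphi$ is $\omega$ with $E$ replaced by the maximally mixed state. With $d=q^{|E|}$, we have $\omega\le d^2\varphi$ and
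\[
S(E|B_n)=\log d-S_{\cM_n}(\omega\|\varphi),\qquad -S(E|D_n)=\log d-S_{\cN_n}(\omega\|\varphi).
\]
The second identity holds because $\Omega$ is a pure state of $E$, $D_n$ and the remaining tensor factor. The density matrices of $\omega$ and $\varphi$ on $\cN_n$ have finite rank, so \eqref{Frenkel} applies there too. Consequently
\[
f_n(\omega;E,\Lambda)=S_{\cN_n}(\omega\|\varphi)-S_{\cM_n}(\omega\|\varphi).
\]

Let $\ell$ be a normal hermitian functional. Kaplansky's density theorem gives $p_{\cM_n}(\ell)\to p_\cM(\ell)$. Any weak cluster point of maximizers for $p_{\cN_n}(\ell)$ lies in $\bigcap_n\cN_n=\cM$, so also $p_{\cN_n}(\ell)\to p_\cM(\ell)$. In \eqref{Frenkel}, both values of $p$ lie in $[0,1]$, and the first vanishes for $\lambda\ge d^2$. By dominated convergence, the two relative entropies have the same limit. This proves (c).

\smallskip
Finally, suppose $\sup_E\lim_nf_n(\omega;E,\Lambda)<\frac14$. Then (a) holds with $C_n=b_0(n)$ and $N_n=b_0(k_n)\setminus b_0(n)$, for $k_n$ growing fast enough. This proves (c)$\Rightarrow$(a) and the last assertion.
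\end{proof}

\subsection{Application to the perturbed states}

Fix $\kappa_0\in(0,1]$ so small that the first bound in \eqref{apriori} is at most $\frac15$ for $\kappa=\kappa_0$. This choice depends only on $q$. Proposition~\ref{prop:apriori} and Theorem~\ref{thm:dichotomy} now prove Theorem~\ref{thm:main}(i). They also give the following uniform statement.

\begin{cor}\label{cor:dini}
For $r\ge1$, let $\varepsilon(r,n)$ be the supremum of $f_n(\omega;E,\Lambda)$ over $\omega\in\cS_{\kappa_0}$, sets $E\subset b_0(2r)$, and axis-parallel quadrants $\Lambda$ with apex within distance $1$ of the origin. Then $\varepsilon(r,n)\to0$ as $n\to\infty$.
\end{cor}

\begin{proof}
There are finitely many pairs $(E,\Lambda)$. For each, the functions $\omega\mapsto f_n(\omega;E,\Lambda)$ are continuous on the compact set $\cS_{\kappa_0}$ and decrease pointwise to zero. By Dini's theorem the convergence is uniform.
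\end{proof}

\section{The topological entanglement entropy}\label{sec:tee}

\subsection{The bootstrap axioms at large scales}

Corollary~\ref{cor:dini} concerns a central region of fixed size, whereas in Theorem~\ref{thm:main}(ii) the central brick grows with the annulus. To bridge this difference, we again cut the generator along a frame. This time we do it in two stages, so that every deletion takes place far from the boundaries that matter at that stage.

\begin{prop}\label{prop:A1}
For $r\ge1$, $L\ge20r$ and $\omega\in\cS_{\kappa_0}$,
\[
\eta_\omega(L)\lesssim r^{-2}+\varepsilon(r,\lfloor L/4\rfloor).
\]
\end{prop}

Letting $L\to\infty$ and then $r\to\infty$ gives Theorem~\ref{thm:main}(ii).

\begin{proof}
By continuity we may take $\omega=\omega_K$ with $\|K\|\le\kappa_0$. We write $\Delta_K$ for $\Delta_{\omega_K}$. Let $C,B,D$ be as in the definition of $\eta_\omega(L)$. Let $C'$ be the rectangle of sites within distance $\lfloor L/2\rfloor$ of $C$, and let $W$ be its frame. Then $W\subset BD$ and $|W|\lesssim L$.

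If $B$ or $D$ is empty, $W$ is at distance at least $L/2-3$ from all the boundaries involved. As in Proposition~\ref{prop:apriori}, we get $\Delta_K(C;B,D)\lesssim L^{-2}$.

Otherwise $B$ and $D$ meet along two straight segments of length $L$. The frame $W$ crosses each of them at a right angle at its middle. Choose sites $z_1,z_2\in W$ next to these segments, and put $n=\lfloor L/4\rfloor$. The layout of the bricks gives two facts.
\begin{enumerate}
\item[(G1)] Every $w\in W$ is at distance at least $\min\{|w-z_1|,|w-z_2|,L/2\}-3$ from the boundaries of $B$, $D$, $CB$ and $CD$.
\item[(G2)] The squares $b_{z_i}(n)$ are disjoint and lie in $BD$. Inside $b_{z_i}(n)$, the set $D\setminus C'$ coincides with an axis-parallel quadrant $\Lambda_i$ whose apex is within distance $1$ of $z_i$.
\end{enumerate}
Define
\begin{gather*}
W_2=W\cap\big(b_{z_1}(r)\cup b_{z_2}(r)\big),\qquad W_1=W\setminus W_2,\qquad E_i=b_{z_i}(2r)\setminus C',\\
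C^+=C'E_1E_2,\qquad B^+=B\setminus C^+,\qquad D^+=D\setminus C^+ .
\end{gather*}

We first delete along $W_1$. By (G1) and Proposition~\ref{prop:delete},
\[
|\Delta_K(C;B,D)-\Delta_{K^{W_1}}(C;B,D)|\lesssim r^{-2}.
\]
Next we enlarge the central region. By Lemma~\ref{lem:ssa}(ii),
\[
\Delta_{K^{W_1}}(C;B,D)\le\Delta_{K^{W_1}}(C^+;B^+,D^+).
\]
Now we delete along $W_2$. For $w\in W_2$ we have $b_w(r)\subset C^+$, so $w$ is at distance at least $r$ from the boundaries of the four new regions. Since $|W_2|\le4r+2$ and $(K^{W_1})^{W_2}=K^W$, Proposition~\ref{prop:delete} gives
\[
|\Delta_{K^{W_1}}(C^+;B^+,D^+)-\Delta_{K^W}(C^+;B^+,D^+)|\lesssim r^{-2}.
\]

It remains to bound $\Delta(C^+;B^+,D^+)$ in the state $\omega_{K^W}\in\cS_{\kappa_0}$. Let $A$ purify $BCD$. By Lemma~\ref{lem:ssa}(i) and the chain rule,
\begin{align*}
\Delta(C^+;B^+,D^+)&=I(A:C'|B^+)+I(A:E_1|B^+C')+I(A:E_2|B^+C'E_1)\\
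&=\Delta(C';B^+,D^+E_1E_2)+\Delta(E_1;B^+C',D^+E_2)+\Delta(E_2;B^+C'E_1,D^+).
\end{align*}
We apply Lemma~\ref{lem:ssa}(ii) to each term. The first is at most $\Delta(C';W\cap B^+,W\setminus B^+)$. The set $W\cap B^+$ is an admissible arc, so this is zero by Lemma~\ref{lem:cut}. By (G2), the term with center $E_i$ is at most
\[
\Delta\big(E_i;\ (b_{z_i}(n)\setminus\Lambda_i)\setminus E_i,\ (b_{z_i}(n)\cap\Lambda_i)\setminus E_i\big).
\]
Since $\cS_{\kappa_0}$ is invariant under translations, this is at most $\varepsilon(r,n)$.
\end{proof}

\subsection{Identification of the limit}

The deformation argument that follows goes back to \cite{KP}; we use it in the entropic form of \cite{SKK}. The device of comparing with a state in which part of the unitary has been removed is also used in \cite{KLLRS}. We write $a\approx b$ if $|a-b|$ is at most an absolute constant times $\eta_\omega(L)$.

\begin{lemma}\label{lem:moves}
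Let $1,\dots,6$ be the neighbors of a brick $0$, in cyclic order, and let $N$ be the annulus they form. In any state $\omega$,
\[
\KP_\omega(0,1,2)\approx\KP_\omega(0,2,3),\qquad 2\LW_\omega(N)\approx\KP_\omega(0,1,2)+\KP_\omega(0,6,1).
\]
\end{lemma}

\begin{proof}
We use two rules. If $B$ and $D$ are complementary sets of consecutive neighbors of a brick $C$, then $S(C|B)\approx-S(C|D)$. If $R$ is a union of bricks other than $C$, and the neighbors of $C$ in $R$ form a consecutive set $B$, possibly empty, then $S(C|R)\approx S(C|B)$. The first rule is the definition of $\eta_\omega(L)$, and the second is Lemma~\ref{lem:ssa}(iii).

They give
\begin{align*}
I(0:2|1)&=S(0|1)-S(0|12)\approx S(0|3456)-S(0|23456)\\
&=S(2|3456)-S(2|03456)\approx S(2|3)-S(2|03)=I(0:2|3).
\end{align*}
Subtracting $I(0:2)$ and using \eqref{KP} proves the first claim.

For the second claim, adding one brick at a time gives
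\[
S(12356)\approx S(56)+S(1|6)+S(2|1)+S(3|2),\qquad S(2356)\approx S(56)+S(2)+S(3|2).
\]
Therefore
\begin{equation}\label{first}
S(1|2356)\approx S(1|6)-I(1:2).
\end{equation}
Next, expanding $S(0123456)$ in two ways gives
\[
S(1|23456)=S(1|023456)+S(0|23456)-S(0|123456)\approx S(1|026)+I(1:0).
\]
We have $S(1|026)=S(1|6)-I(1:0|6)-I(1:2|06)$. The second rule at brick $2$ gives $I(1:2|06)\approx I(1:2|0)$. Hence
\begin{equation}\label{second}
S(1|23456)\approx S(1|6)-I(1:0|6)-I(1:2|0)+I(1:0).
\end{equation}
The difference of \eqref{first} and \eqref{second} is
\[
I(1:4|2356)\approx\big[I(1:2|0)-I(1:2)\big]+\big[I(1:0|6)-I(1:0)\big],
\]
which is the second claim by \eqref{KP}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Let $\eta(L)$ be the supremum of $\eta_\omega(L)$ over $\cS_{\kappa_0}$. By part (ii), $\eta(L)\to0$. By continuity and translation invariance, it suffices to consider $\omega=\omega_K$ and a triple $T$ contained in $b_0(5L)$.

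Let $W=\bZ^2\setminus b_0(10L)$ and $\omega'=\omega_{K^W}$. Applying Proposition~\ref{prop:delete} to the seven regions in \eqref{KP} gives
\[
|\KP_\omega(T)-\KP_{\omega'}(T)|\lesssim L^{-1}.
\]
The translate $T'=T+(20L,0)$ is again a triple, and it lies outside $b_0(10L)$. There $\omega'$ agrees with $\sigma$, so
\[
\KP_{\omega'}(T')=\KP_\sigma(T')=\KP_\sigma(T).
\]
The triples $T$ and $T'$ are joined by a chain of triples in which consecutive members share two bricks. The length of the chain does not depend on $L$. Since $\omega'\in\cS_{\kappa_0}$, Lemma~\ref{lem:moves} shows that each step changes $\KP_{\omega'}$ by $\lesssim\eta(L)$. Altogether,
\[
|\KP_\omega(T)-\KP_\sigma(T)|\lesssim L^{-1}+\eta(L)\longrightarrow0 .
\]
The statement for $\LW$ follows by applying the second part of Lemma~\ref{lem:moves} to both $\omega$ and $\sigma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BMNS} S. Bachmann, S. Michalakis, B. Nachtergaele and R. Sims, \emph{Automorphic equivalence within gapped phases of quantum lattice systems}, Commun. Math. Phys. 309 (2012), 835--871.

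\bibitem{BHM} S. Bravyi, M. B. Hastings and S. Michalakis, \emph{Topological quantum order: stability under local perturbations}, J. Math. Phys. 51 (2010), 093512.

\bibitem{Cui} S. X. Cui et al., \emph{Kitaev's quantum double model as an error correcting code}, Quantum 4 (2020), 331.

\bibitem{FR} O. Fawzi and R. Renner, \emph{Quantum conditional mutual information and approximate Markov chains}, Commun. Math. Phys. 340 (2015), 575--611.

\bibitem{FN} L. Fiedler and P. Naaijkens, \emph{Haag duality for Kitaev's quantum double model for abelian groups}, Rev. Math. Phys. 27 (2015), 1550021.

\bibitem{Frenkel} P. E. Frenkel, \emph{Integral formula for quantum relative entropy implies data processing inequality}, Quantum 7 (2023), 1102.

\bibitem{HH} G. B. Hal\'asz and A. Hamma, \emph{Probing topological order with R\'enyi entropy}, Phys. Rev. A 86 (2012), 062330.

\bibitem{HIZ} A. Hamma, R. Ionicioiu and P. Zanardi, \emph{Bipartite entanglement and entropic boundary law in lattice spin systems}, Phys. Rev. A 71 (2005), 022315.

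\bibitem{HW} M. B. Hastings and X.-G. Wen, \emph{Quasiadiabatic continuation of quantum states: the stability of topological ground-state degeneracy and emergent gauge invariance}, Phys. Rev. B 72 (2005), 045141.

\bibitem{HT} C. Hirche and M. Tomamichel, \emph{Quantum R\'enyi and $f$-divergences from integral representations}, Commun. Math. Phys. 405 (2024), 208.

\bibitem{KB} K. Kato and F. G. S. L. Brand\~ao, \emph{Toy model of boundary states with spurious topological entanglement entropy}, Phys. Rev. Research 2 (2020), 032005.

\bibitem{Kim} I. H. Kim, \emph{Perturbative analysis of topological entanglement entropy from conditional independence}, Phys. Rev. B 86 (2012), 245116.

\bibitem{KLLRS} I. H. Kim, M. Levin, T.-C. Lin, D. Ranard and B. Shi, \emph{Universal lower bound on topological entanglement entropy}, Phys. Rev. Lett. 131 (2023), 166601.

\bibitem{KP} A. Kitaev and J. Preskill, \emph{Topological entanglement entropy}, Phys. Rev. Lett. 96 (2006), 110404.

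\bibitem{Levin} M. Levin, \emph{Physical proof of the topological entanglement entropy inequality}, Phys. Rev. B 110 (2024), 165154.

\bibitem{LW} M. Levin and X.-G. Wen, \emph{Detecting topological order in a ground state wave function}, Phys. Rev. Lett. 96 (2006), 110405.

\bibitem{LR} E. H. Lieb and M. B. Ruskai, \emph{Proof of the strong subadditivity of quantum-mechanical entropy}, J. Math. Phys. 14 (1973), 1938--1941.

\bibitem{LSW} L. van Luijk, A. Stottmeister and H. Wilming, \emph{Uniqueness of purifications is equivalent to Haag duality}, preprint (2025).

\bibitem{MZ} S. Michalakis and J. P. Zwolak, \emph{Stability of frustration-free Hamiltonians}, Commun. Math. Phys. 322 (2013), 277--302.

\bibitem{Naa} P. Naaijkens, \emph{Haag duality and the distal split property for cones in the toric code}, Lett. Math. Phys. 101 (2012), 341--354.

\bibitem{NSY2} B. Nachtergaele, R. Sims and A. Young, \emph{Quasi-locality bounds for quantum lattice systems. Part II. Perturbations of frustration-free spin models with gapped ground states}, arXiv:2010.15337.

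\bibitem{NSY3} B. Nachtergaele, R. Sims and A. Young, \emph{Stability of the bulk gap for frustration-free topologically ordered quantum lattice systems}, arXiv:2102.07209.

\bibitem{Ogata} Y. Ogata, \emph{A derivation of braided $C^*$-tensor categories from gapped ground states satisfying the approximate Haag duality}, J. Math. Phys. 63 (2022), 011902.

\bibitem{OPR} Y. Ogata, D. P\'erez-Garc\'ia and A. Ruiz-de-Alarc\'on, \emph{Haag duality for 2D quantum spin systems}, preprint (2025).

\bibitem{OAI} OpenAI, \emph{A two-dimensional area law from a global spectral gap}, preprint (2026), github.com/openai/math.

\bibitem{QW} Y. Qiu and Z. Wang, \emph{Ground subspaces of topological phases of matter as error correcting codes}, Ann. Phys. 422 (2020), 168318.

\bibitem{SKK} B. Shi, K. Kato and I. H. Kim, \emph{Fusion rules from entanglement}, Ann. Phys. 418 (2020), 168164.

\bibitem{VMV} K. Van Acoleyen, M. Mari\"en and F. Verstraete, \emph{Entanglement rates and area laws}, Phys. Rev. Lett. 111 (2013), 170501.

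\bibitem{WDC} D. J. Williamson, A. Dua and M. Cheng, \emph{Spurious topological entanglement entropy from subsystem symmetries}, Phys. Rev. Lett. 122 (2019), 140506.

\bibitem{Yi} J. Yi, K. Li, C. Liu, Z. Li and L. Zou, \emph{Universal decay of (conditional) mutual information in gapped pure- and mixed-state quantum matter}, preprint (2025).

\bibitem{ZH} L. Zou and J. Haah, \emph{Spurious long-range entanglement and replica correlation length}, Phys. Rev. B 94 (2016), 075151.

\end{thebibliography}

\end{document}
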